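\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{The Four-Thirds Law for Eikonal Equations in Weakly Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the large scale speed of a front governed by the eikonal equation, or by the G-equation, in a stationary random medium whose fluctuations have a small amplitude $\sigma$. Kerstein and Ashurst predicted in 1992 that the randomness raises the speed by an amount of order $\sigma^{4/3}$. We prove this in every dimension $d\ge2$, in the sharp form $1+\kappa\sigma^{4/3}+o(\sigma^{4/3})$, uniformly in the direction. The constant $\kappa$ is the ground state energy of a directed polymer, in agreement with the asymptotic analysis of Mayo and Kerstein, and depends on the medium only through its covariance. The medium may be non-Gaussian, anisotropic, rough and long range correlated. We then compute $\kappa$ up to factors which depend only on $d$. For an isotropic medium it is comparable to the sum, over the octaves of the spectrum, of the energy in the octave raised to the power $2/3$. The results cover the log-normal slowness with any Mat\'ern covariance.
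\end{abstract}

\section{Introduction}
We consider a front which moves by Huygens' principle through a stationary random medium in $\R^d$. The local speed is $1$ plus a centred fluctuation of amplitude $\sigma$. Over long distances the front travels at a deterministic effective speed. We find the leading correction to this speed when $\sigma$ is small.

The question arises in seismology, where first arrivals select the fast parts of the medium and cause a velocity shift (Roth et al.\ \cite{RMS}), and in combustion, where the effective speed is the turbulent burning velocity. Existence of the effective speed is well understood; see, e.g., Armstrong and Souganidis \cite{AS} for coercive Hamilton-Jacobi equations, Cardaliaguet and Souganidis \cite{CS} for the G-equation, and LaGatta and Wehr \cite{LW} for random Riemannian metrics. These results rest on subadditivity and do not give its size. Perturbation theory suggests a correction of order $\sigma^2$, which for flames is the law of Clavin and Williams \cite{CW}. Kerstein and Ashurst \cite{KA92,KA94} argued, from scaling and simulations, that in a random medium the correct order is $\sigma^{4/3}$. Mayo and Kerstein \cite{MK07} derived this law for isotropic media by an asymptotic reduction to the inviscid Burgers equation with white in time forcing, and identified the prefactor with the energy density of that equation. In \cite{MK08} they bound the prefactor from above by the non-rigorous replica method. The reduction describes a front of small slope over distances of order $\sigma^{-2/3}$. The effective speed, however, is defined by letting the distance tend to infinity first, and it involves all paths, including those which turn back. We know of no estimates which justify exchanging these limits, and of no rigorous proof that the correction is $O(\sigma^{4/3})$.

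The closest rigorous work known to us is that of Ding and Goswami \cite{DG} on Liouville first passage percolation. Their Section 2 shows how switching between two parallel lines gains order $\sigma^{4/3}$ in a planar Gaussian field. This bounds the travel time from one side. Otto et al.\ \cite{OPW} analyse directed curves in a Brownian potential, where all scales contribute equally to the energy, and Cheng et al.\ \cite{COP} treat a related isoperimetric problem with white noise. For a different perturbation, namely rare defects on a lattice, Basdevant et al.\ \cite{BGT} obtain the first order behaviour of the time constant.

In this paper, we prove that the effective slowness in the direction $e$ satisfies
\[
\mu_\sigma(e)=1-\kappa(e)\sigma^{4/3}+o(\sigma^{4/3}),
\]
where $\kappa(e)$ is given by the variational problem \eqref{eq:kappa}. We also characterize the size of $\kappa$. If the medium is isotropic and $E_j$ is its energy at wave numbers between $2^j$ and $2^{j+1}$, then
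\[
c\sum_{j\in\Z}E_j^{2/3}\le\kappa\le C\sum_{j\in\Z}E_j^{2/3},
\]
with $c$ and $C$ depending only on $d$. Thus the quadratic law fails for every nontrivial isotropic slowness, and every nontrivial isotropic incompressible flow, in the class we consider.

Our starting point is the method which Yeo and Hoang \cite{YH} use for Bayesian inversion of the log-normal eikonal equation in a bounded domain. They bound the Euclidean length of a minimizing path by the ratio of the largest to the smallest slowness. They then compare two media by evaluating the travel time of one along a minimizer of the other. This allows them to truncate a summable expansion of the logarithm of the slowness. We apply the length bound in every ball, which makes it invariant under dilations and usable in the whole space. The comparison then removes the extreme values of the slowness. A further step is needed for the truncation, as its error must be small compared with $\sigma^{4/3}$. For this we integrate by parts in the direction of propagation, in the way that E et al.\ \cite{EKMS} define the action of the randomly forced Burgers equation. We also use greedy lattice animals \cite{CGGK,Martin}, and the shear invariance of the limiting problem, which is familiar from Bakhtin et al.\ \cite{BCK}.

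The rest of the paper has four sections. Section \ref{sec:setting} describes the medium, defines $\kappa$ and constructs fast paths. Section \ref{sec:approx} shows that no path is faster, and ends with the main result, Theorem \ref{thm:main}. Section \ref{sec:spectrum} estimates $\kappa$ in terms of the spectrum. Section \ref{sec:examples} applies the results to the log-normal slowness, the G-equation and isotropic media. The standard inequalities that we use are stated in Appendix \ref{app}.

The letters $c$ and $C$ stand for positive constants which may vary from line to line. Unless we say otherwise, they depend only on $d$ and on the constant $K$ of Assumption \ref{ass}.

\section{The eikonal equation in a weakly random medium}\label{sec:setting}
\subsection{Setting up of the problem}
Let $d\ge2$. A random field on $\R^d$ has \emph{range} $r$ if its restrictions to any two sets at distance greater than $r$ are independent. We call a field $f$ \emph{$K$-admissible} if it is stationary and centred, has range $1$ and $C^2$ paths, and satisfies
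\[
\E\exp\big(K^{-2}\|f\|_{C^2(B_1)}^2\big)\le2,
\]
where $B_1$ is the unit ball. The medium is a field $F=(\phi,\psi)$ with values in $\R\times\R^d$. We write $|F|=|\phi|+|\psi|$ and make the following assumption.

\begin{ass}\label{ass}
We have $F=\sum_{i\ge1}b_iF_i$, where $b_i\ge0$, $\sum_ib_i\le1$, and the series converges locally uniformly almost surely. The fields $F_i$ are jointly stationary, and $(F_1,\dots,F_J)$ has finite range for each $J$. There are a constant $K$ and lengths $r_i>0$ such that each $F_i(r_i\,\cdot)$ is $K$-admissible.
\end{ass}

The lengths $r_i$ are arbitrary. They may accumulate at $0$ and at $\infty$, so $F$ need not be differentiable or have integrable correlations. The slowness at $x$ in the direction of a unit vector $v$ is
\begin{equation}\label{eq:s}
s(x,v)=\exp\big(\sigma(\phi(x)+\psi(x)\cdot v)\big),\qquad 0<\sigma\le1/8.
\end{equation}
For a polygonal path $\xi$, we denote by $|\xi|$ its length, by $d\ell$ its arc length element and by $v$ its unit tangent. The travel time from the origin is
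\[
T(x)=\inf\Big\{\int_\xi s\,d\ell:\ \xi\text{ is a polygon from }0\text{ to }x\Big\}.
\]
When $\psi=0$ this is Fermat's formula for the solution of $|\nabla T|=e^{\sigma\phi}$, $T(0)=0$. The field $\psi$ accounts for advection. All our path functionals are continuous in the vertices, so their extrema over deterministic classes of polygons are measurable.

For a unit vector $e$, the function $n\mapsto\E T(ne)$ on $(0,\infty)$ is subadditive and at most $Cn$. The effective slowness is
\begin{equation}\label{eq:mu}
\mu_\sigma(e)=\lim_{n\to\infty}\frac{\E T(ne)}n=\inf_{n>0}\frac{\E T(ne)}n .
\end{equation}
As the medium is mixing, Kingman's theorem shows that this is also the almost sure limit of $T(ne)/n$.

To obtain uniformity in the direction, we let the direction vary. \emph{A limit $\sigma\to0$ is always taken along a sequence, together with unit vectors $e_\sigma\to e$.} We use orthonormal coordinates $x=(t,y)\in\R\times\R^{d-1}$ whose first axis is $e_\sigma$, with frames converging to a frame for $e$. We put
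\[
\theta=\sigma^{2/3},\qquad g=-(\phi+\psi\cdot e_\sigma).
\]
We define $g_i$ from $F_i$ in the same way, and set $g^J=\sum_{i\le J}b_ig_i$ and $\eps_J=\sum_{i>J}b_i$. Along a path, $dt=v_1d\ell$ with $v_1=v\cdot e_\sigma$. The \emph{excess length} of $\xi$ is
\begin{equation}\label{eq:excess}
X(\xi)=\int_\xi(1-v_1)\,d\ell=\frac12\int_\xi|v-e_\sigma|^2d\ell .
\end{equation}
Since $\phi+\psi\cdot v+gv_1=\phi(1-v_1)+\psi\cdot(v-v_1e_\sigma)$, we have
\begin{equation}\label{eq:lin}
|\phi+\psi\cdot v+gv_1|\le|F|\,|v-e_\sigma|.
\end{equation}

\subsection{The limiting variational problem}
In the limiting direction $e$, let
\[
R^J(y)=\int_\R\E[g^J(0,0)g^J(t,y)]\,dt,\qquad \Gamma^J(y)=2(R^J(0)-R^J(y)).
\]

\begin{lem}\label{lem:clt}
Let $w_1,\dots,w_p$ be step functions of compact support, and let $y_1,\dots,y_p:\R\to\R^{d-1}$ be Lipschitz. As $\sigma\to0$, the variables
\[
\theta^{1/2}\int w_a(\theta t)\,g^J(t,y_a(\theta t))\,dt,\qquad a=1,\dots,p,
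\]
converge jointly in law, and with their second moments, to centred Gaussian variables with covariances $\int w_aw_b\,R^J(y_a-y_b)\,d\tau$.
\end{lem}
\begin{proof}
Let $C_\sigma$ be the covariance function of $g^J$ in the coordinates attached to $e_\sigma$. These functions are supported in a fixed ball and converge uniformly to a continuous limit. The covariance of two of the variables is
\[
\iint w_a(\tau)w_b(\tau+\theta u)\,C_\sigma\big(u,y_b(\tau+\theta u)-y_a(\tau)\big)\,du\,d\tau,
\]
which has the stated limit. Cut the $t$ axis into unit intervals. A linear combination of the variables is then a sum of $O(1/\theta)$ centred terms, which have a fixed range of dependence and fourth moments $O(\theta^2)$. The central limit theorem for finitely dependent triangular arrays applies.
\end{proof}

We now pass to the whole series. The variable $g_i(t,y)-g_i(t,0)$ has variance at most $C\min(1,|y|^2/r_i^2)\le C|y|/r_i$. Two such variables are independent if their values of $t$ differ by more than $r_i$. Hence, for all $\theta,L>0$ and all $i$,
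\begin{equation}\label{eq:level}
\E\Big|\theta^{1/2}\int_0^{L/\theta}\big(g_i(t,y(\theta t))-g_i(t,0)\big)dt\Big|^2\le C\int_0^L|y(\tau)|\,d\tau .
\end{equation}
By Lemma \ref{lem:clt}, \eqref{eq:level} and Minkowski's inequality, in the fixed direction $e$ the limit
\begin{equation}\label{eq:Gamma}
\Gamma_e(y)=\lim_{n\to\infty}\frac1n\E\Big|\int_0^n\big(g(t,y)-g(t,0)\big)dt\Big|^2
\end{equation}
exists. So does the corresponding limit $\Gamma^{>J}$ for $g-g^J$, and
\begin{equation}\label{eq:Gammatail}
\big|\Gamma_e(y)^{1/2}-\Gamma^J(y)^{1/2}\big|\le\Gamma^{>J}(y)^{1/2}\le C\eps_J|y|^{1/2}.
\end{equation}
These functions are continuous, even and negative definite, vanish at $0$, and are bounded by $C|y|$. By the L\'evy-Khintchine formula, each of them has the form
\begin{equation}\label{eq:LK}
\Gamma(y)=2\int(1-\cos k\cdot y)\,\nu(dk),
\end{equation}
where $\nu$ is a symmetric measure on $\R^{d-1}\setminus\{0\}$ which integrates $\min(1,|k|^2)$.

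For any $\Gamma$ of the form \eqref{eq:LK}, let $\Xi,\Xi'$ be independent white noises with intensity $d\tau\,\nu(dk)$. For $y\in H_0^1((0,L);\R^{d-1})$ we set
\[
W(y)=\int_0^L\!\!\int(\cos k\cdot y(\tau)-1)\,d\Xi+\int_0^L\!\!\int\sin k\cdot y(\tau)\,d\Xi',\qquad D(y)=\frac12\int_0^L|y'|^2d\tau .
\]
Then $\E|W(y)-W(z)|^2=\int_0^L\Gamma(y-z)\,d\tau$. We define
\begin{equation}\label{eq:kappa}
\kappa[\Gamma]=\sup_{L>0}\frac1L\,\E\sup_{y\in H^1_0((0,L);\R^{d-1})}\big(W(y)-D(y)\big),\qquad \kappa(e)=\kappa[\Gamma_e].
\end{equation}
Here $\E\sup$ means the supremum of the expected maxima over finite subsets. Up to its sign, $\kappa$ is the ground state energy per unit length of a directed polymer in a potential which is white in $\tau$.

\begin{lem}\label{lem:kappa}
For $a,r,\beta,L>0$, we have $\kappa[a^2\Gamma]=a^{4/3}\kappa[\Gamma]$, $\kappa[r\Gamma(\cdot/r)]=\kappa[\Gamma]$ and
\begin{equation}\label{eq:beta}
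\E\sup_{y\in H_0^1((0,L);\R^{d-1})}\big(W(y)-\beta D(y)\big)\le\beta^{-1/3}\kappa[\Gamma]L .
\end{equation}
If $\Gamma\le\Gamma'+\Gamma''$, then $\kappa[\Gamma]^{3/4}\le\kappa[\Gamma']^{3/4}+\kappa[\Gamma'']^{3/4}$.
\end{lem}
\begin{proof}
Stretching $\tau$ by a factor $\lambda$ multiplies $L$ by $\lambda$, $W$ by $\lambda^{1/2}$ in law, and $D$ by $\lambda^{-1}$. The choices $\lambda=a^{-2/3}$ and $\lambda=\beta^{2/3}$ give the first identity and \eqref{eq:beta}. If we stretch both $\tau$ and $y$ by $r$ and replace $\Gamma$ by $r\Gamma(\cdot/r)$, then $L$, $W$ and $D$ are all multiplied by $r$. This gives the second identity. Finally, we compare $W$ with the sum of independent processes for $\Gamma'$ and $\Gamma''$ by Lemma \ref{lem:gauss}(i). From \eqref{eq:beta}, $\kappa[\Gamma]\le\beta^{-1/3}\kappa[\Gamma']+(1-\beta)^{-1/3}\kappa[\Gamma'']$ for $0<\beta<1$. We minimize over $\beta$.
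\end{proof}

One half of the four-thirds law follows by choosing the best of finitely many paths.

\begin{prop}\label{prop:fast}
We have $\liminf_{\sigma\to0}\sigma^{-4/3}(1-\mu_\sigma(e_\sigma))\ge\kappa(e)$.
\end{prop}
\begin{proof}
Fix $L$ and a finite set $\mathcal Y$ of piecewise linear functions in $H^1_0((0,L);\R^{d-1})$. For $y\in\mathcal Y$, the polygon $\xi_y(t)=(t,y(\theta t))$, $0\le t\le L/\theta$, has length at most $L/\theta+\theta D(y)$, and $|v-e_\sigma|=O(\theta)$ on it. From $e^u\le1+u+u^2e^{|u|}$ and \eqref{eq:lin},
\[
\int_{\xi_y}s\,d\ell\le\frac L\theta-\sigma\int_0^{L/\theta}g(t,0)\,dt-\theta\big(W_\sigma(y)-D(y)\big)+\int_{\xi_y}\big(\sigma|F||v-e_\sigma|+\sigma^2|F|^2e^{|F|}\big)d\ell,
\]
where $W_\sigma(y)=\theta^{1/2}\int_0^{L/\theta}(g(t,y(\theta t))-g(t,0))\,dt$. The second term on the right is centred and does not depend on $y$. The last term is nonnegative, with expectation $O(\sigma)=o(\theta)$. By \eqref{eq:level}, replacing $g$ by $g^J$ changes $W_\sigma(y)$ by $O(\eps_J)$ in $L^2$, uniformly in $\sigma$. Lemma \ref{lem:clt} and \eqref{eq:Gammatail} therefore show that $(W_\sigma(y))_{y\in\mathcal Y}$ is bounded in $L^2$ and converges in law to $(W(y))_{y\in\mathcal Y}$, with $\Gamma=\Gamma_e$. Taking $n=L/\theta$ in \eqref{eq:mu}, we get
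\[
\mu_\sigma(e_\sigma)\le1-\frac{\theta^2}L\,\E\max_{y\in\mathcal Y}\big(W(y)-D(y)\big)+o(\theta^2).
\]
Piecewise linear functions are dense in $H_0^1$, and $W$ is continuous in mean square. We take the supremum over $\mathcal Y$ and $L$.
\end{proof}

\section{Approximation of the effective slowness}\label{sec:approx}
We now prove the opposite inequality. We first replace the travel time by a functional which is linear in the medium. We then estimate this functional for the truncated medium, and finally remove the truncation.

\subsection{The linearized problem}
Let $\PP_n(\Lambda)$ be the set of polygons $\xi$ from $0$ to $ne_\sigma$ such that $|\xi|\le\Lambda n$, and such that the length of $\xi$ in every closed ball of radius $r$ is at most $\Lambda r$, for all $r>0$. The next lemma is a local form of the length bound in \cite{YH}.

\begin{lem}\label{lem:length}
If a slowness takes values in $[\alpha,\alpha']\subset(0,\infty)$, the infimum defining its travel time from $0$ to $ne_\sigma$ can be restricted to $\PP_n(8\alpha'/\alpha)$.
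\end{lem}
\begin{proof}
Let $\Lambda=8\alpha'/\alpha$. Suppose that a polygon has length more than $\Lambda r$ in a closed ball of radius $r$. Then at least five of its edges meet the ball. Replace the part between the first and the last visit to the ball by a chord. This removes a time of at least $8\alpha'r$, adds at most $2\alpha'r$, and lowers the number of edges. After finitely many steps the condition on balls holds. If the resulting polygon is longer than $\Lambda n$, it is slower than the straight segment, which belongs to $\PP_n(\Lambda)$.
\end{proof}

\begin{lem}\label{lem:exp}
For all $n>0$ and $\Lambda\ge2$,
\[
\E\sup_{\xi\in\PP_n(\Lambda)}\int_\xi e^{|F|}d\ell\le C\Lambda^2n .
\]
The same bound holds for each $F_i$.
\end{lem}
\begin{proof}
By convexity $e^{|F|}\le1+\sum_ib_ie^{|F_i|}$, so it is enough to consider $F_i$. The statement is invariant under dilations, so we may take $r_i=1$. If $\Lambda n\le1$, the integral is at most $\Lambda n\sup_{B_1}e^{|F_i|}$. Otherwise, the closed unit lattice cubes which meet $\xi$ are indexed by a connected subset of $\Z^d$ which contains $0$ and has at most $C\Lambda n$ elements. The length of $\xi$ in each cube is at most $C\Lambda$. The suprema of $e^{|F_i|}$ over the cubes have bounded moments of every order, and they are independent and identically distributed within each residue class of $\Z^d$ modulo $3$. We apply Lemma \ref{lem:animal} to each class, after placing independent copies at the other sites.
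\end{proof}

Let $\PP_n=\PP_n(32)$. For a centred scalar field $f$, we define
\[
M_n(f)=\sup_{\xi\in\PP_n}\Big(\int_\xi f\,dt-X(\xi)\Big),\qquad M(f)=\limsup_{n\to\infty}\frac{\E M_n(f)}n .
\]
The straight segment shows that $M(f)\ge0$. As $M_n(f(\cdot/r))=rM_{n/r}(f)$, the number $M(f)$ is invariant under dilations of $f$.

\begin{prop}\label{prop:linear}
With $\sigma'=\sigma/(1-\sigma^{1/3})$, we have $1-\mu_\sigma(e_\sigma)\le M(\sigma'g)+C\sigma^{5/3}$.
\end{prop}
\begin{proof}
For $j\ge1$, let $s_j=\min(2,\max(s,2^{-j}))$, and let $T_j$ be the travel time from $0$ to $ne_\sigma$ for $s_j$. On any given polygon, $s\ge s_j$ for all large $j$. Thus $T(ne_\sigma)\ge\lim_jT_j$. The functions $s_j$ and $s_{j+1}$ differ only where $s<2^{-j}$, and there $e^{|F|}\ge2^{j/\sigma}$. We evaluate the travel time for $s_j$ on almost minimizing paths for $s_{j+1}$, chosen by Lemma \ref{lem:length}. This gives
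\[
T_j-T_{j+1}\le\sup_{\xi\in\PP_n(2^{j+5})}\int_\xi(s_j-s_{j+1})\,d\ell\le2^{-j-j/\sigma}\sup_{\xi\in\PP_n(2^{j+5})}\int_\xi e^{|F|}d\ell .
\]
From Lemma \ref{lem:exp},
\begin{equation}\label{eq:clip}
\E T_1-\E T(ne_\sigma)\le Cn\sum_{j\ge1}2^{j-j/\sigma}\le C\sigma^2n .
\end{equation}
Let $\eps=\sigma^{1/3}$. We use $\min(2,e^u)\ge1+u-u^2$, then \eqref{eq:lin}, and then $\sigma|F||v-e_\sigma|\le\eps(1-v_1)+\sigma^2|F|^2/(2\eps)$. For $\xi\in\PP_n$ we obtain
\[
\int_\xi s_1d\ell\ge n+(1-\eps)X(\xi)-\sigma\int_\xi g\,dt-\frac{2\sigma^2}\eps\int_\xi|F|^2d\ell .
\]
Lemmas \ref{lem:length} and \ref{lem:exp} give $\E T_1\ge n-(1-\eps)\E M_n(\sigma'g)-C\sigma^{5/3}n$. Together with \eqref{eq:clip}, this proves the claim.
\end{proof}

\subsection{The truncated problem}
Let $f$ be a scalar $K$-admissible field. For $0<\theta\le\delta\le1$, we average $f$ over the length $h=\delta/\theta$ in the direction of propagation, and use the slow variable $\tau=\theta t$:
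\[
f_h(t,y)=\frac1h\int_0^hf(t+u,y)\,du,\qquad G(\tau,y)=\theta^{-1/2}f_h(\tau/\theta,y).
\]
In integrals along a path, $G$ is evaluated at $(\theta t,y)$. We write $\bar n=\theta n$ and $\bar X=X(\xi)/\theta$. By \eqref{eq:excess} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:dy}
\int_\xi|dy|\le(2|\xi|X(\xi))^{1/2}\le8(\bar n\bar X)^{1/2}\qquad\text{for }\xi\in\PP_n .
\end{equation}

\begin{lem}\label{lem:average}
(i) For fixed $\delta$ and a fixed compact set, the laws of $G$ are tight in the uniform norm and $\sup|G|$ has Gaussian tails, uniformly in $\theta$ and $f$.

(ii) There are random variables $Z\ge0$ and $Z_n$, with $\E Z\le C$ and $\E Z_n=0$, such that for all $\xi\in\PP_n$, with $U=\bar n+(\bar n\bar X)^{1/2}+Z$,
\begin{align}
\theta\int_\xi G^2d\ell&\le CU/\delta,\label{eq:G2}\\
\theta^{1/2}\int_\xi f\,dt&\le\int_\xi G\,d\tau+Z_n+C(\delta U\bar X)^{1/2}.\label{eq:parts}
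\end{align}
\end{lem}
\begin{proof}
Let $\Phi(t,y)=-\int_0^h(1-u/h)f(t+u,y)\,du$, so that $f=f_h+\partial_t\Phi$. At the point $(ha,y)$, the field $h^{1/2}f_h$ and the components of $h^{-1/2}\nabla_y\Phi$ have the form
\[
S(a,y)=h^{-1/2}\int w(t/h-a)\,\tilde f(t,y)\,dt .
\]
Here $w$ is a fixed function of bounded variation supported in $[0,1]$, and $\tilde f$ is $f$ or one of its first derivatives. Cut the integral into unit intervals and sort them modulo $3$. Each class gives a sum of independent centred variables. The squared sub-Gaussian norm of such a sum is at most $C$ times the sum of the squared norms of its terms. Hence, on $[0,1]^d$, the sub-Gaussian norm of $S(a,y)$ is at most $C$, and that of $S(a,y)-S(a',y')$ is at most $C(|a-a'|^{1/2}+|y-y'|)$. By Dudley's chaining bound \cite[Chapter 8]{V}, the fields $S$ are tight on $[0,1]^d$ and $\sup|S|$ has sub-Gaussian norm at most $C$. This proves (i), since $G(\delta a,y)=\delta^{-1/2}h^{1/2}f_h(ha,y)$.

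Let $Y=hf_h^2+h^{-1}|\nabla_y\Phi|^2$. Tile $\R^d$ by translates of $[0,h]\times[0,1]^{d-1}$, indexed by $z\in\Z^d$, and let $Y_z$ be the supremum of $Y$ on the cell $z$. We have just shown that $\E\exp(Y_z/C)\le2$. The $Y_z$ are independent within each residue class modulo $4$. By H\"older's inequality, $\E\exp(c\sum_{z\in\mathcal A}Y_z)\le2^{|\mathcal A|}$ for every finite set $\mathcal A$. There are at most $C^m$ connected sets of size $m$ which contain $0$. Summing over these sets, we find that for a sufficiently large constant $C_0$,
\[
Z=1+\sup_{\mathcal A\ni0\text{ connected}}\Big(\sum_{z\in\mathcal A}Y_z-C_0|\mathcal A|\Big)^+
\]
has $\E Z\le C$. The cells which meet $\xi$ form such a set, of size at most $C(1+|\xi|/h+\int_\xi|dy|)$. The length of $\xi$ in each cell is at most $Ch$. With \eqref{eq:dy} and $\theta h\le1$, this gives
\[
\theta\int_\xi Y\,d\ell\le C\theta h\Big(Z+\frac{|\xi|}h+\int_\xi|dy|\Big)\le CU .
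\]
As $G^2\le Y/\delta$, we get \eqref{eq:G2}. Further,
\[
\int_\xi f\,dt=\int_\xi f_h\,dt+\Phi(n,0)-\Phi(0,0)-\int_\xi\nabla_y\Phi\cdot dy .
\]
By \eqref{eq:excess}, the last integral is at most $(h\int_\xi Yd\ell)^{1/2}(2X(\xi))^{1/2}$ in absolute value. Multiplying by $\theta^{1/2}$, we obtain \eqref{eq:parts} with $Z_n=\theta^{1/2}(\Phi(n,0)-\Phi(0,0))$.
\end{proof}

This already gives the exponent $4/3$.

\begin{prop}\label{prop:order}
If $f$ is $K$-admissible and $0<\sigma\le1$, then $M(\sigma f)\le C\sigma^{4/3}$.
\end{prop}
\begin{proof}
Take $\delta=1$. By \eqref{eq:G2} and the Cauchy-Schwarz inequality, $\int_\xi G\,d\tau\le C(\bar nU)^{1/2}\le CU$. As $\sigma/\theta=\theta^{1/2}$, we deduce from \eqref{eq:parts} and Young's inequality that
\[
\frac1\theta\Big(\sigma\int_\xi f\,dt-X(\xi)\Big)\le Z_n+CU-\frac{\bar X}2\le Z_n+C(\bar n+Z).
\]
Hence $\E M_n(\sigma f)\le C\theta^2n+C\theta$.
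\end{proof}

We next find the sharp constant for the truncated medium.

\begin{prop}\label{prop:sharp}
For each $J$, we have $\limsup_{\sigma\to0}\sigma^{-4/3}M(\sigma g^J)\le\kappa[\Gamma^J]$.
\end{prop}
\begin{proof}
We may assume that $\kappa=\kappa[\Gamma^J]$ is finite. Both sides are invariant under dilations. We may thus also assume that $f=g^J$ is admissible, with a constant which depends on $J$ but not on $\sigma$. In this proof, constants may depend on $J$. Fix $\eps\in(0,1/6)$ and put $\beta=1-3\eps$. We shall choose $\delta\le1$ and $A\ge1$ in terms of $\eps$. We then fix $L\ge5$, and take $\theta$ small in terms of all these parameters.

\emph{Step 1: cutting the path.} Let $\xi\in\PP_n$ and $N=\lfloor\bar n/L\rfloor$. Cut $\xi$ at its first visits to the hyperplanes $\tau=jL$, $0\le j\le N$. This produces pieces $\xi_0,\dots,\xi_{N-1}$ and a remainder. Their excess lengths are nonnegative and add up to $X(\xi)$. Call $\xi_j$ good if $X(\xi_j)\le\theta AL$. At most $\bar X/(AL)$ pieces are not good. So $\theta$ times the total length of these pieces and of the remainder is at most
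\[
\bar X/A+L+\theta^2\bar X\le2(\bar X+AL)/A .
\]
By \eqref{eq:G2} and the Cauchy-Schwarz inequality, their contribution to $\int_\xi G\,d\tau$ is at most $C(A\delta)^{-1/2}(\bar X+AL+U)$. Note that $U\le2(\bar n+\bar X+Z)$. We choose $\delta$, and then $A$, so that the sum of this contribution and the last term of \eqref{eq:parts} is at most $2\eps(\bar n+\bar X+Z+AL)$.

For $z,z'\in\Z^{d-1}$, consider the polygons $\zeta$ with $X(\zeta)\le\theta AL$ which go from $\{\tau=jL,\ y\in z+[0,1]^{d-1}\}$ to $\{\tau=(j+1)L,\ y\in z'+[0,1]^{d-1}\}$. Let
\[
H_j(z,z')=\sup_\zeta\Big(\int_\zeta G\,d\tau-\beta X(\zeta)/\theta\Big)^+,
\]
with value $0$ if there is no such polygon. Let $z_j$ be the integer part of the $y$ coordinate of the $j$th cut point. Then $z_0=0$, and $\sum_j|z_{j+1}-z_j|\le C_1(\bar n+\bar X)$ by \eqref{eq:dy}. With $\eta=\eps/C_1$, we conclude that
\begin{equation}\label{eq:blocks}
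\frac{M_n(\sigma f)}\theta\le\sup_{z_1,\dots,z_N}\sum_{j=0}^{N-1}\big(H_j(z_j,z_{j+1})-\eta|z_{j+1}-z_j|\big)+3\eps\bar n+Z_n+2\eps(Z+AL).
\end{equation}

\emph{Step 2: one block.} By stationarity it is enough to study $H_0(0,z)$. Parametrize $\zeta$ as $(\tau(u),y(u))$, where $u$ is $\theta$ times the arc length. Then $0\le u\le L+\theta X(\zeta)$, and by \eqref{eq:excess},
\[
\int|1-\tau'(u)|\,du=\theta X(\zeta)\le\theta^2AL,\qquad \frac12\int|y'(u)|^2du\le\frac{X(\zeta)}\theta\le AL .
\]
For small $\theta$, all these paths therefore lie in a fixed compact box with $-1\le\tau\le L+1$, and $H_0(0,z)=0$ for $z$ outside a fixed finite set. Moreover $|y(L)-z|_\infty\le2$, and
\[
\Big|\int_\zeta G\,d\tau-\int_0^LG(u,y(u))\,du\Big|\le L\,\omega_G(\theta^2AL)+2\theta^2AL\sup|G| ,
\]
where the supremum and the modulus of continuity $\omega_G$ refer to the box. The right side tends to $0$ in probability by Lemma \ref{lem:average}(i). Thus $H_0(0,z)\le\Psi(G)^++o(1)$ in probability, where
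\[
\Psi(G)=\sup\Big\{\int_0^LG(u,y(u))\,du-\beta D(y):\ D(y)\le AL,\ |y(0)|_\infty\le2,\ |y(L)-z|_\infty\le2\Big\}.
\]
By Lemmas \ref{lem:clt} and \ref{lem:average}(i), $G$ converges in law, locally uniformly, to the continuous centred Gaussian field $G_0$ with covariance
\[
\rho(\tau-\tau')R^J(y-y'),\qquad \rho(\tau)=\delta^{-1}(1-|\tau|/\delta)^+ .
\]
The functional $\Psi$ is continuous, and $H_0(0,z)\le(L+1)\sup|G|$ has uniform Gaussian tails. Therefore, for every $\lambda>0$,
\begin{equation}\label{eq:limitmgf}
\limsup_{\sigma\to0}\E e^{2\lambda H_0(0,z)}\le1+\E e^{2\lambda\Psi(G_0)} .
\end{equation}

From here on, constants may also depend on $\eps$, but not on $L$ or $z$. Since $\rho\ge0$ and $\int\rho=1$, on any interval $I$ we have
\begin{gather}
\Var\int_I\big(G_0(u,y(u))-G_0(u,\tilde y(u))\big)du\le\int_I\Gamma^J(y-\tilde y)\,du,\label{eq:var1}\\
\Var\int_IG_0(u,y(u))\,du\le R^J(0)|I| .\label{eq:var2}
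\end{gather}
Extend each $y$ in the definition of $\Psi$ to $[-1,L+1]$ by two affine pieces, so that $y(-1)=0$ and $y(L+1)=z$. This changes the functional by at most $C$ plus the suprema of $|G_0|$ over two fixed boxes of bounded size. Write $y=y_*+y_0$, where $y_*$ is the affine function with these end values and $y_0\in H^1_0((-1,L+1);\R^{d-1})$. Then $D(y)\ge D(y_0)$. The function $y_*$ cancels on the right side of \eqref{eq:var1}. Lemma \ref{lem:gauss}(i) and \eqref{eq:beta} thus give
\[
\E\Psi(G_0)\le\beta^{-1/3}\kappa\,(L+2)+C .
\]
Take $\lambda=L^{-1/2}$. From \eqref{eq:limitmgf}, \eqref{eq:var2} and Lemma \ref{lem:gauss}(ii), for all sufficiently small $\sigma$ and all $j,z,z'$,
\begin{equation}\label{eq:mgf}
\E e^{2\lambda H_j(z,z')}\le\exp\big(2\lambda(\beta^{-1/3}\kappa L+CL^{1/2})\big).
\end{equation}

\emph{Step 3: summing over the blocks.} The variables $H_j(z,z')$ are determined by $f$ in the slab $jL-1\le\tau\le(j+1)L+2$. For a fixed sequence $(z_j)$, the terms with even $j$ are therefore independent, and so are those with odd $j$. The Cauchy-Schwarz inequality gives
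\[
\E\exp\Big(\lambda\sum_jH_j(z_j,z_{j+1})\Big)\le\prod_j\Big(\E e^{2\lambda H_j(z_j,z_{j+1})}\Big)^{1/2}.
\]
We bound the exponential of the supremum in \eqref{eq:blocks} by the sum over all sequences. By Jensen's inequality and \eqref{eq:mgf}, the expectation of this supremum is at most
\[
N\Big(\beta^{-1/3}\kappa L+CL^{1/2}+\frac1\lambda\log\sum_{z\in\Z^{d-1}}e^{-\lambda\eta|z|}\Big)\le\bar n\big(\beta^{-1/3}\kappa+CL^{-1/2}\log L\big).
\]
The smallness required of $\sigma$ does not depend on $n$. We divide \eqref{eq:blocks} by $\bar n$, take expectations, and let $n\to\infty$ and then $\sigma\to0$. This yields
\[
\limsup_{\sigma\to0}\theta^{-2}M(\sigma f)\le(1-3\eps)^{-1/3}\kappa+3\eps+CL^{-1/2}\log L .
\]
It remains to let $L\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Removing the truncation}
We can now prove the four-thirds law.

\begin{thm}\label{thm:main}
Under Assumption \ref{ass}, the function $\kappa(e)$ defined by \eqref{eq:Gamma} and \eqref{eq:kappa} is continuous on the unit sphere, and $0\le\kappa(e)\le C$. As $\sigma\to0$, uniformly in $e$,
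\[
\mu_\sigma(e)=1-\kappa(e)\sigma^{4/3}+o(\sigma^{4/3}).
\]
\end{thm}
\begin{proof}
The functional $M_n$ is a supremum of affine functionals, and $M_n(0)=0$. By Lemma \ref{lem:exp}, $\E|M_n(\sigma g_i)|\le Cn$ for all $i$ and $n$. By dilation invariance and Proposition \ref{prop:order}, $M(\sigma g_i)\le C\sigma^{4/3}$ for all $i$ and all $\sigma\le1$. Convexity and Fatou's lemma therefore give $M(\sigma g)\le C\sigma^{4/3}$ and, when $\eps_J<1$,
\begin{equation}\label{eq:trunc}
M(\sigma g)\le(1-\eps_J)M\Big(\frac{\sigma g^J}{1-\eps_J}\Big)+C\eps_J\sigma^{4/3}.
\end{equation}
With Propositions \ref{prop:fast} and \ref{prop:linear}, the first of these bounds shows that $\kappa(e)\le C$. With Propositions \ref{prop:linear} and \ref{prop:sharp}, the second shows that
\begin{equation}\label{eq:almost}
\limsup_{\sigma\to0}\sigma^{-4/3}(1-\mu_\sigma(e_\sigma))\le(1-\eps_J)^{-1/3}\kappa[\Gamma^J]+C\eps_J .
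\end{equation}

We claim that $\limsup_J\kappa[\Gamma^J]\le\kappa(e)$. This is clear if some $\eps_J$ vanishes. Otherwise, the field $\eps_J^{-1}\sum_{i>J}b_iF_i$ satisfies Assumption \ref{ass} with the same $K$. Applying the bound $\kappa\le C$ to it, we get $\kappa[\Gamma^{>J}]\le C\eps_J^{4/3}$. By \eqref{eq:Gammatail}, $\Gamma^J\le(1+\eps_J)\Gamma_e+(1+1/\eps_J)\Gamma^{>J}$. Lemma \ref{lem:kappa} then gives
\[
\kappa[\Gamma^J]^{3/4}\le(1+\eps_J)^{1/2}\kappa(e)^{3/4}+C\eps_J^{1/2},
\]
which proves the claim.

We let $J\to\infty$ in \eqref{eq:almost} and use Proposition \ref{prop:fast}. It follows that $\sigma^{-4/3}(1-\mu_\sigma(e_\sigma))\to\kappa(e)$ along every sequence $(\sigma,e_\sigma)\to(0,e)$. As the sphere is compact, this implies that $\kappa$ is continuous and that the convergence is uniform.
\end{proof}

\begin{remark}
Comparing the medium and its truncation directly along minimizers, as in \cite{YH}, leads to an error of order $\sigma\eps_J$. For fixed $J$ this exceeds the effect which we want to measure. The error in \eqref{eq:trunc} is $\sigma^{4/3}\eps_J$. Its constant does not involve the lengths $r_i$, because the class $\PP_n$ has no preferred scale.
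\end{remark}

\section{Dependence of the constant on the spectrum}\label{sec:spectrum}
We now determine the size of $\kappa[\Gamma]$ for every $\Gamma$ of the form \eqref{eq:LK}. For $j\in\Z$, let
\[
\nu_j=\nu(\{2^j\le|k|<2^{j+1}\}),\qquad A_j=(2^j\nu_j)^{2/3}.
\]
For an interval $I$ and a continuous path $y$, we define
\[
W_j(I,y)=\int_I\int_{2^j\le|k|<2^{j+1}}\big(\cos k\cdot y(\tau)\,d\Xi+\sin k\cdot y(\tau)\,d\Xi'\big),
\]
and $W_j(y)=W_j((0,L),y)$. These processes are independent, and $W(y)=\sum_j(W_j(y)-W_j(0))$ in $L^2$. The law of $W_j$ does not change when a deterministic path is added to its argument. The lower bound below adds triangular bumps scale by scale, as in \cite{OPW}; see also \cite{DG}.

\begin{lem}\label{lem:lower}
We have $\kappa[\Gamma]\ge c\sum_jA_j$, where $c$ depends only on $d$.
\end{lem}
\begin{proof}
Let $j$ range over a finite set of indices with $\nu_j>0$. Let the $t_j$ be integer powers of $2$, and let $L$ be the largest of them. For each $j$, choose a coordinate $k_l$ such that the integral of $k_l^2$ with respect to $\nu$ over the $j$th shell is at least $4^j\nu_j/(d-1)$. Partition $(0,L)$ into intervals $I$ of length $t_j$. Let $p_I$ be the symmetric tent function on $I$, of height $2^{-j-1}$, in the $l$th coordinate direction. In increasing order of $j$, define
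\[
\widetilde W_j(I,z)=W_j\Big(I,z+\sum_{i<j}y_i\Big),\qquad \Delta_I(z)=\widetilde W_j(I,z+p_I)-\widetilde W_j(I,z-p_I),
\]
and $y_j=\sum_I\sign(\Delta_I(0))\,p_I$. The path $\sum_{i<j}y_i$ takes finitely many values and is determined by $(W_i)_{i<j}$. So $\widetilde W_j$ has the law of $W_j$ and is independent of $(W_i)_{i<j}$. Hence the $\widetilde W_j$ are independent, and the $y_j$ are independent and centred. For $y=\sum_jy_j$ we get $\E D(y)=\frac L2\sum_j4^{-j}t_j^{-2}$.

For a deterministic path $z$ with $|z|\le2^{-j-1}$, we have $|k\cdot z|\le1$ and $|k\cdot p_I|\le1$ on the $j$th shell. Thus
\[
\Cov(\Delta_I(0),\Delta_I(z))=4\int_I\int_{2^j\le|k|<2^{j+1}}\sin^2(k\cdot p_I)\cos(k\cdot z)\,\nu(dk)\,d\tau\ge\frac12\Var\Delta_I(0),
\]
and $\Var\Delta_I(0)\ge ct_j\nu_j$. It follows that
\[
\E\widetilde W_j(I,z+y_j)=\frac12\E\big[\sign(\Delta_I(0))\Delta_I(z)\big]=\frac{\Cov(\Delta_I(0),\Delta_I(z))}{(2\pi\Var\Delta_I(0))^{1/2}}\ge c(t_j\nu_j)^{1/2}.
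\]
We apply this conditionally on $z=\sum_{i>j}y_i$, which is independent of $\widetilde W_j$ and satisfies $|z|\le2^{-j-1}$. The result is $\E W_j(y)\ge cL(\nu_j/t_j)^{1/2}$. By Lemma \ref{lem:gauss}(i), the shells which we left out can only increase the expected supremum. Therefore
\[
\kappa[\Gamma]\ge\sum_j\big(c(\nu_j/t_j)^{1/2}-4^{-j}t_j^{-2}\big).
\]
With $t_j=a_j2^{-j}A_j^{-1/2}$, the $j$th term equals $(ca_j^{-1/2}-a_j^{-2})A_j$. We choose $a_j\in[C,2C]$ with $C$ large, and then let the set of indices increase.
\end{proof}

For the upper bound, we assign to each shell the part of $D$ which lies near one frequency in $\tau$.

\begin{lem}\label{lem:upper}
We have $\kappa[\Gamma]\le C\sum_jA_j$, where $C$ depends only on $d$.
\end{lem}
\begin{proof}
We may assume that $0<\sum_jA_j<\infty$. Let $B_j=\sum_i2^{-|i-j|}A_i$ and $\omega_j=2^jB_j^{1/2}$. Then
\[
\sum_jB_j=3\sum_jA_j,\qquad \omega_{j+1}\ge\sqrt2\,\omega_j,\qquad \nu_j\le B_j^2/\omega_j .
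\]
Put $w(a)=c_0\min(a,1/a)^{1/2}$, with an absolute constant $c_0$ so small that $\sum_jw(\lambda/\omega_j)\le1/2$ for all $\lambda>0$. Let $y_m$ be the coefficients of $y$ in the orthonormal sine basis of $L^2((0,L);\R^{d-1})$. The frequencies $\lambda_m$ are the positive multiples of $\pi/L$, each repeated $d-1$ times. We have
\[
D(y)=\frac12\sum_m\lambda_m^2y_m^2\ge\sum_jQ_j(y),\qquad Q_j(y)=\sum_mw(\lambda_m/\omega_j)\lambda_m^2y_m^2 .
\]
It thus suffices to show that $\E\sup_y(W_j(y)-Q_j(y))\le CB_jL$ for each $j$.

Put $x_m=2^j\omega_j^{1/2}y_m$ and $\widehat W(x)=\omega_jW_j(y)/B_j$. Then
\[
\Var\widehat W(x)\le L\omega_j,\qquad \E|\widehat W(x)-\widehat W(x')|^2\le4\sum_m(x_m-x_m')^2,\qquad \frac{\omega_j}{B_j}Q_j(y)=\sum_mq_mx_m^2,
\]
where $q_m=q(\lambda_m/\omega_j)$ and $q(a)=a^2w(a)$. Let $\mathcal S$ be the finite set of $m$ with $q_m<1$. For $z\in\Z^{\mathcal S}$, let $\Psi_z$ be the supremum of $\widehat W(x)-\sum_{m\notin\mathcal S}q_mx_m^2$ over those $x$ with $|x_m-z_m|\le1/2$ for all $m\in\mathcal S$. By Lemma \ref{lem:gauss}(i), we can compare $\widehat W(x)$ with $2\sum_m\gamma_mx_m$, where the $\gamma_m$ are independent standard Gaussian variables. Maximizing each coordinate separately, we find
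\[
\E\Psi_z\le|\mathcal S|+\sum_{m\notin\mathcal S}q_m^{-1}.
\]
On the set which defines $\Psi_z$ we have $x_m^2\ge z_m^2/4$ for $m\in\mathcal S$. Jensen's inequality and Lemma \ref{lem:gauss}(ii) give
\begin{align*}
\E\sup_x\Big(\widehat W(x)-\sum_mq_mx_m^2\Big)&\le\log\sum_{z}\exp\Big(-\frac14\sum_{m\in\mathcal S}q_mz_m^2\Big)\E e^{\Psi_z}\\
&\le\frac{L\omega_j}2+C\sum_m\log(1+q_m^{-1}).
\end{align*}
The function $\log(1+1/q(a))$ is decreasing and integrable on $(0,\infty)$, so the last sum is at most $CL\omega_j$. We multiply by $B_j/\omega_j$ to finish the proof.
\end{proof}

Lemmas \ref{lem:lower} and \ref{lem:upper} together give the following result.

\begin{thm}\label{thm:spectrum}
There are constants $c,C>0$, depending only on $d$, such that for every $\Gamma$ of the form \eqref{eq:LK},
\[
c\sum_{j\in\Z}(2^j\nu_j)^{2/3}\le\kappa[\Gamma]\le C\sum_{j\in\Z}(2^j\nu_j)^{2/3}.
\]
In particular, in Theorem \ref{thm:main} we have $\kappa(e)>0$ if and only if $\Gamma_e$ is not identically zero.
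\end{thm}

\begin{remark}
For a Brownian potential with $d=2$, the measure $\nu$ is a multiple of $k^{-2}dk$ and all the terms of the series are equal. This agrees with the logarithmic divergence found in \cite{OPW}. Theorem \ref{thm:spectrum} gives a necessary and sufficient condition for the energy to be finite. It is a two-sided rigorous counterpart of the replica bounds of \cite{MK08}, although it does not recover their numerical constants.
\end{remark}

\section{Examples}\label{sec:examples}
First, we consider the log-normal slowness $e^{\sigma\phi}$. Let $\phi$ be the convolution of white noise on $\R^d$ with a kernel $\chi$ which is smooth away from $0$. Suppose that for some $\alpha>0$ and all $l\ge0$,
\begin{equation}\label{eq:kernel}
|\nabla^l\chi(x)|\le C_l|x|^{-d/2-l}\min(|x|,|x|^{-1})^\alpha .
\end{equation}
Gaussian kernels and Bessel kernels of order greater than $d/2$ satisfy this condition. They give the squared exponential covariance and all the Mat\'ern covariances. For $0<\alpha<d/2$, the kernel $(1+|x|^2)^{-d/4-\alpha/2}$ also satisfies it, and gives a covariance which decays like $|x|^{-2\alpha}$.

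\begin{prop}
Under \eqref{eq:kernel}, the medium $(\phi,0)$ satisfies Assumption \ref{ass}. Hence Theorem \ref{thm:main} holds for the equation $|\nabla T|=e^{\sigma\phi}$.
\end{prop}
\begin{proof}
Split $\chi$ by a smooth dyadic partition of unity into pieces supported in $\{2^{i-1}\le|x|\le2^{i+1}\}$, $i\in\Z$. Let $\phi_i$ be the corresponding fields. Then $\phi_i$ has range $r_i=2^{i+2}$, and each finite subfamily has finite range. By \eqref{eq:kernel}, the derivatives of $\phi_i(r_i\,\cdot)$ of any fixed order have standard deviation $O(2^{-\alpha|i|})$. Take $b_i=c2^{-\alpha|i|}$ with sum $1$. Sobolev embedding and Gaussian concentration show that the fields $b_i^{-1}\phi_i(r_i\,\cdot)$ are admissible with a common constant. On a fixed ball, $\E\sup|\phi_i|=O(2^{-\alpha|i|}(1+|i|)^{1/2})$. So the series converges locally uniformly almost surely.
\end{proof}

Next, we consider the G-equation
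\[
\partial_tu+(1+\sigma a(x))|\nabla u|+\sigma V(x)\cdot\nabla u=0,
\]
in which $t$ now denotes time. Suppose that $F=(-a,-V)$ satisfies Assumption \ref{ass}, and has a deterministic bound and a deterministic modulus of continuity. For small $\sigma$, the Hamiltonian is convex and coercive. The largest speed available in the direction $v$ is
\[
\sigma V\cdot v+\big((1+\sigma a)^2-\sigma^2|V-(V\cdot v)v|^2\big)^{1/2}.
\]
Let $\tilde s$ be its reciprocal, and let $\tilde\mu_\sigma$ be the effective slowness \eqref{eq:mu} for $\tilde s$. The effective Hamiltonian is the support function of the limit shape (see \cite{AS}),
\[
\overline H_\sigma(p)=\max_{|e|=1}\frac{p\cdot e}{\tilde\mu_\sigma(e)} .
\]
For a unit vector $p$, it is the speed of a plane front with normal $p$.

\begin{prop}
Uniformly for $|p|=1$, we have $\overline H_\sigma(p)=1+\kappa(p)\sigma^{4/3}+o(\sigma^{4/3})$.
\end{prop}
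\begin{proof}
As $F$ is bounded, $\tilde s=se^{O(\sigma^2)}$ uniformly, with $s$ as in \eqref{eq:s}. So $\tilde\mu_\sigma$ also has the expansion of Theorem \ref{thm:main}. Taking $e=p$ gives the lower bound. A maximizing $e$ must satisfy $p\cdot e\ge1-O(\sigma^{4/3})$. The upper bound then follows from $p\cdot e\le1$ and the uniform continuity of $\kappa$.
\end{proof}

Finally, we consider isotropic media. Let $\mathfrak m$ be the trace of the spectral measure of $F$ on $\R^d$, and let $E_j=\mathfrak m(\{2^j\le|k|<2^{j+1}\})$. The averages of $F$ over large balls tend to $0$ in $L^2$. Hence $\mathfrak m$ has no atom at $0$, and some $E_j$ is positive unless $F=0$.

\begin{prop}
Let Assumption \ref{ass} hold, and let the law of $F$ be invariant under orthogonal transformations. Suppose that either $\psi=0$, or $\phi=0$ and $\psi$ is divergence free. Then $\kappa$ does not depend on $e$, and
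\[
c\sum_jE_j^{2/3}\le\kappa\le C\sum_jE_j^{2/3},
\]
with constants depending only on $d$. In particular, $\kappa>0$ unless $F=0$.
\end{prop}
\begin{proof}
The spectral measure of $g$ is $P(k)\mathfrak m(dk)$, where $P=1$ in the first case and $P=(1-k_1^2/|k|^2)/(d-1)$ in the second. Writing $k=(k_1,k')$, we have
\[
\Gamma_e(y)=\lim_{n\to\infty}\int2(1-\cos k'\cdot y)\,\mathcal F_n(k_1)P(k)\,\mathfrak m(dk),\qquad \mathcal F_n(u)=\frac1n\Big|\int_0^ne^{itu}dt\Big|^2 .
\]
The Fej\'er kernel $\mathcal F_n$ has integral $2\pi$, and $\mathcal F_n(u)\le\min(n,4/(nu^2))\le2/|u|$. The measure $\mathfrak m$ is a mixture of the uniform laws on the spheres $|k|=r$, with a finite mixing measure $\mathfrak e(dr)$. Under such a law, $k_1$ has a continuous density on $[-r/2,r/2]$, which is bounded by $C/r$ and equals $c/r$ at $0$. The contribution of one sphere is therefore at most $Cr^{-1}\min(1,r^2|y|^2)\le C|y|$. As $n\to\infty$, it tends to $c'/r$ times the average of $2(1-\cos k'\cdot y)$ over $|k'|=r$. By dominated convergence, $\nu$ is the orthogonally invariant measure with radial part $c'r^{-1}\mathfrak e(dr)$. Thus $2^j\nu_j$ is comparable to $E_j$, and Theorem \ref{thm:spectrum} applies.
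\end{proof}

\begin{remark}
Our results concern media which do not depend on time. The proof gives no rate for the remainder $o(\sigma^{4/3})$, and it does not identify the leading correction in directions where $\Gamma_e$ vanishes.
\end{remark}

\appendix
\section{Some inequalities}\label{app}
The first lemma states the Sudakov-Fernique inequality and Gaussian concentration; see \cite[Chapter 2]{AT}. Both extend to countable families by monotone convergence.

\begin{lem}\label{lem:gauss}
Let $(Y_a)$ and $(Y_a')$ be finite Gaussian families.

(i) If $\E Y_a=\E Y'_a$ and $\Var(Y_a-Y_b)\le\Var(Y_a'-Y_b')$ for all $a,b$, then $\E\max_aY_a\le\E\max_aY'_a$.

(ii) For $\lambda>0$, we have $\log\E\exp(\lambda\max_aY_a)\le\lambda\,\E\max_aY_a+\frac12\lambda^2\max_a\Var Y_a$.
\end{lem}

The second lemma is due to Martin \cite{Martin}, following Cox et al.\ \cite{CGGK}.

\begin{lem}\label{lem:animal}
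Let $(Y_z)_{z\in\Z^d}$ be nonnegative, independent and identically distributed. For every $m\ge1$,
\[
\E\max_{\mathcal A}\sum_{z\in\mathcal A}Y_z\le C(d)\,m\int_0^\infty\mathbb P(Y_0>u)^{1/d}du,
\]
where the maximum is over the connected subsets of $\Z^d$ which contain $0$ and have at most $m$ elements.
\end{lem}

\end{document}
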